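\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\dt}{\partial_t}
\newcommand{\dx}{\partial_x}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

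\title[White noise for the Benjamin--Ono equation on the line]
{Invariance of white noise for the Benjamin--Ono equation on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Benjamin--Ono equation on the real line with white noise initial data. Wick ordering a quadratic term in the Lax operator leads to a logarithmically divergent Galilean shift. After this shift, smooth periodic solutions converge almost surely when we remove first the regularization and then the periodicity. The limit is global and continuous in time, and it defines a flow which preserves white noise on the line.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Benjamin--Ono equation}
We consider the Benjamin--Ono equation (BO) on the real line:
\begin{equation}\label{BO}
\dt u=\dx\big(|D|u-u^2\big),\qquad (t,x)\in\R\times\R,
\end{equation}
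where $u$ is real-valued and $D=-i\dx$. This equation is Hamiltonian and conserves $\int u^2dx$. It is globally well-posed in $H^\sigma$ for $\sigma>-\frac12$, both on the circle \cite{GKT} and on the line \cite{KLV}, and this range is sharp. On the circle, G\'erard and Topalov \cite{GT} reached a logarithmic refinement of $H^{-1/2}$.

Our goal is to solve \eqref{BO} with white noise initial data and to prove that white noise is invariant. Such data fail to be in $H^{-1/2}$ on every interval, and they do not decay.

\subsection{White noise}
White noise $\xi$ is the centered Gaussian distribution on $\R$ with $\E[\xi(x)\xi(y)]=\delta(x-y)$. Its law is formally $Z^{-1}e^{-\frac12\int u^2dx}du$, so Liouville's theorem suggests that it is invariant under \eqref{BO}. For the Korteweg--de Vries equation (KdV), the corresponding statement was proved on the circle by Quastel and Valk\'o \cite{QV} and Oh \cite{Oh}, and on the line by Killip, Murphy, and Vi\c san \cite{KMV}. The last paper is the closest predecessor of ours.

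For BO on the circle, Deng \cite{Deng} proved invariance of the Gibbs measure, and smoother invariant measures were studied in \cite{TV,DTV}. Tzvetkov \cite{Tz} constructed invariant measures on $H^\sigma$ for each $\sigma>-\frac12$. He also posed the problem of white noise data on the circle, and found in Birkhoff coordinates the logarithmic shift used below. We know of no earlier invariance result for BO on the line.

Two features separate this problem from that for KdV. The Lax operator of BO has to be renormalized. It is also nonlocal, so the exponential decay of Green functions exploited in \cite{KMV} is not available.

\subsection{Wick renormalization}
Let $\ell\ge16$ be dyadic, $\T_\ell=\R/\ell\Z$, and $h=2\pi/\ell$. We use the inner product $\ip fg=\ell^{-1}\int_{\T_\ell}f\bar g\,dx$, its norm $\|\cdot\|$, and the orthonormal basis $e_\eta=e^{i\eta x}$, $\eta\in h\Z$. Let $\Pi$ be the projection onto $L^2_+=\overline{\operatorname{span}}\{e_\eta:\eta\ge0\}$, and let $P_s$ be the projection onto $\{|\eta|\le s\}$. Put $u_+=\Pi u$ and $u_-=u-u_+$. On $L^2_+$ we define
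\[
T_uf=\Pi(uf),\qquad Sf=e_hf,\qquad L_u=D-T_u .
\]
The operator $L_u$ is the Lax operator of BO.

Let $\xi^\ell$ be the periodic extension of $\xi|_{[-\ell/2,\ell/2)}$. Then $\xi^\ell=\ell^{-1/2}\sum g_\eta e_\eta$, where the $g_\eta$, $\eta\ge0$, are independent standard Gaussians, $g_0$ is real, the others are complex, and $g_{-\eta}=\bar g_\eta$. Let $\fm$ be either $\mathbf 1_{[-1,1]}$ (the sharp cutoff) or the Fourier transform of a real even $C_c^\infty$ function of integral one (a mollifier). For $N\in\mathbb N$, set
\[
\xi_N=\fm(D/N)\xi^\ell,\qquad
c_N=\frac1{2\pi}\int_1^\infty \fm(\eta/N)^2\,\frac{d\eta}\eta=\frac{\log N}{2\pi}+O(1).
\]
The second term in the Born series of $L_u$ contains $\Pi u_-(D-\ld)^{-1}u_+$. For $u=\xi_N$, its expectation diverges like $c_N$. Wick ordering this term amounts to replacing $L_{\xi_N}$ by
\[
\cL_N=L_{\xi_N}+c_N,\qquad R_N(\ld)=(\cL_N-\ld)^{-1}.
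\]
Note that $c_N$ does not depend on $\ell$.

Below, $p<\infty$ and $\alpha>0$ are arbitrary. Implicit constants may depend on them, but not on $\ell$ unless we say so.

\begin{proposition}\label{P1}
There are a random self-adjoint operator $\cL$ on $L^2_+$, independent of $\fm$, and a random variable $K\geq1$ with $\|K\|_{L^p(\Omega)}\les\ell^\alpha$, such that $R(\ld)=(\cL-\ld)^{-1}$ almost surely satisfies
\[
\|R_N(\ld)-R(\ld)\|\les K^C(1+|\ld|)^2N^{-1/400},\qquad |\Im\ld|\ge1,\quad N\geq 1 .
\]
\end{proposition}

The noise can be read off from $\cL$, almost uniformly in the period.

\begin{proposition}\label{P2}
Let $1\le s\le\ka$ be dyadic and $\ld=i\ka$. Then
\[
\Big\|\,\big\|P_s\big(\ld^2R(\ld)+\ld+\tfrac1{2\pi}\log(-\ld)+D-T_{\xi^\ell}\big)P_s\big\|\,\Big\|_{L^p(\Omega)}\les\ell^\alpha s^2\ka^{-1/3}.
\]
\end{proposition}

\subsection{Invariant dynamics for the renormalized equation}
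Since $L_u+c=L_{u-c}$, the renormalized equation is
\begin{equation}\label{RBO}
\dt v_N=\dx\big(|D|v_N-v_N^2+2c_Nv_N\big),\qquad v_N|_{t=0}=\xi_N .
\end{equation}
Equivalently, $v_N-c_N$ solves \eqref{BO}, and so does $v_N(t,x-2c_Nt)$. In particular $v_N$ is smooth and global \cite{Mol}. Fix $\sigma<-\frac12$; we may assume $\sigma>-1$. We first need the periodic dynamics, with control of the constants as $\ell$ grows.

\begin{proposition}\label{P3}
Almost surely, $v_N$ converges in $\mathcal D'(\R\times\T_\ell)$ to some $u_\ell\in C(\R;H^\sigma(\T_\ell))$, independent of $\fm$, with $u_\ell(0)=\xi^\ell$. The maps $\Phi^\ell_t:\xi^\ell\mapsto u_\ell(t)$ preserve the law of $\xi^\ell$, commute with translations, and satisfy $\Phi^\ell_{t+t'}=\Phi^\ell_{t'}\circ\Phi^\ell_t$ almost everywhere. There is $\theta=\theta(\sigma)>0$ such that, for $\zeta\in C_c^\infty(\R)$,
\begin{equation}\label{holder}
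\|\zeta(u_\ell(t)-u_\ell(t'))\|_{L^p(\Omega;H^\sigma(\R))}\les\ell^\alpha|t-t'|^\theta .
\end{equation}
\end{proposition}

The main estimate of the paper says that distant noise has little influence.

\begin{proposition}\label{P4}
Let $\xi_1$ and $\xi_2$ be white noises of periods $\ell$ and $\ell/2$, coupled in any way such that they agree on $(-\ell/5,\ell/5)$. There is $\delta=\delta(\sigma)>0$ such that, for $\zeta\in C_c^\infty(\R)$ and $t_0>0$,
\[
\sup_{|t|\le t_0}\big\|\zeta\big(\Phi^\ell_t(\xi_1)-\Phi^{\ell/2}_t(\xi_2)\big)\big\|_{L^2(\Omega;H^\sigma(\R))}\les\ell^{-\delta}.
\]
\end{proposition}

We can now state our main result.

\begin{theorem}\label{T1}
Let $\xi$ be white noise on $\R$. Almost surely, the limit
\[
u=\lim_{\ell\to\infty}u_\ell=\lim_{\ell\to\infty}\lim_{N\to\infty}v_N
\]
exists, the outer limit being in $C(\R;H^\sigma_\loc(\R))$ for every $\sigma<-\frac12$. It does not depend on $\fm$, and $u(0)=\xi$. For every $t\in\R$, the random distribution $u(t)$ is white noise on $\R$. Moreover, for all $t,t'\in\R$, the measurable maps $\Phi_t:\xi\mapsto u(t)$ satisfy $\Phi_{t+t'}=\Phi_{t'}\circ\Phi_t$ and commute with each translation, almost everywhere.
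\end{theorem}

The square of white noise is not defined. As in \cite{KMV}, we express the equation for $u$ through a Green function. For $\Im z,\Im z'>0$, put
\[
k_z=\ell^{-1/2}\sum_{\eta\ge0}e^{-i\eta\bar z}e_\eta,\qquad
\cG^\ell_\ld[\xi^\ell](z,z')=\ip{R(\ld)k_{z'}}{k_z},\qquad
u_+'(z)=\frac1{2\pi i}\int_\R\frac{u(x)\,dx}{(x-z)^2}.
\]

\begin{theorem}\label{T2}
For $\Im\ld\ge1$, the limit $\cG_\ld[\xi]=\lim_{\ell\to\infty}\cG^\ell_\ld[\xi^\ell]$ exists in $L^2(\Omega)$. It is not trivial: $i\ka\,\cG_{i\ka}[\xi](z,z)\to-(4\pi\Im z)^{-1}$ in probability as $\ka\to\infty$ dyadically. With $u$ as in Theorem \ref{T1}, the function $\cG=\cG_\ld[u(t)]$ almost surely satisfies the time-integrated form of
\begin{equation}\label{green}
\dt\cG=i(\partial_z^2-\partial_{\bar z'}^2)\cG+2\ld(\partial_z+\partial_{\bar z'})\cG
+2\Big(u_+'(t,z)+\overline{u_+'(t,z')}\Big)\cG .
\end{equation}
\end{theorem}

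For smooth solutions, \eqref{green} is the Lax equation. Linear equations of this form for BO appear in \cite{DK}.

Our starting point is the scheme of Oh and Thomann \cite{OT}, which builds on \cite{AC,BTT}. One subtracts the Wick counterterm, controls the rest by the Wiener chaos estimate, uses truncated flows that exactly preserve the measure, and turns fixed-time bounds into space-time bounds by invariance. Here the nonlinearity has no meaning at a fixed time, so we apply this scheme to the resolvent of the Lax operator and to flows commuting with BO.

The new ingredient is the proof of Proposition \ref{P4}. A slowly varying cutoff commutes with $\cL$ up to a small operator and an operator of low rank. The explicit formula of G\'erard \cite{G} evaluates these errors along an \emph{orthonormal} sequence, so the low-rank part does not accumulate. This replaces the missing decay, and it gives convergence of the whole sequence rather than tightness.

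\begin{remark}
Several other ideas are borrowed. The splitting of the resolvent in Section \ref{S2} is modeled on paracontrolled calculus \cite{GIP} and interior-boundary conditions \cite{LS}. The commuting flows come from \cite{GK}, and approximation by such flows is the method of \cite{KMV,KLV}. Estimating a truncation error only at time zero is an idea from \cite{TV}.
\end{remark}

\begin{remark}
Scaling and Galilean invariance extend the results to white noise of any intensity and any constant mean. The limit in $N$ is proved only in the sense of space-time distributions, and the periods are dyadic. We do not claim uniqueness among all solutions of \eqref{green}.
\end{remark}

Section \ref{S2} contains the proofs of Propositions \ref{P1} and \ref{P2}. Propositions \ref{P3} and \ref{P4} are proved in Sections \ref{S3} and \ref{S4}, and the two theorems in Section \ref{S5}.

\section{Construction of the renormalized Lax operator}\label{S2}

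Throughout, $\eps=\frac1{100}$, and $J,H,s,\ka\ge1$ are dyadic. Fix an even $\varphi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$, and let $\varphi_J=\varphi(\cdot/J)$. Everything in this section also holds on $\T_\ell$ for white noise of period $\ell/2$. Indeed, the probabilistic bounds concern only functions of $x$, and the remaining arguments are deterministic.

\subsection{Wiener chaos estimates}
Given a smooth real function $u$ and $c\in\R$, define
\[
q_{s,\ka}=\varphi_s(D)\big[u_-\cdot(D-i\ka)^{-1}u_+\big]-c,\qquad s\le\ka .
\]
Let $\Xi=(u,(q_{H,H})_H)$, with the norm
\[
\|\Xi\|=\sup_JJ^{-\frac12-\eps}\|\varphi_J(D)u_+\|_{L^\infty}+\sup_HH^{-\eps}\|q_{H,H}\|_{L^\infty}.
\]
We write $\Xi_N$ when $(u,c)=(\xi_N,c_N)$.

\begin{lemma}\label{L:wick}
The sequence $\Xi_N$ has an almost sure limit $\Xi_\infty$, independent of $\fm$. The variable
\[
K=1+\|\Xi_\infty\|+\sup_NN^{\eps/4}\|\Xi_N-\Xi_\infty\|
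\]
satisfies $\|K\|_{L^p(\Omega)}\les\ell^\alpha$. Moreover,
\begin{equation}\label{qsmall}
\limsup_{N\to\infty}\big\|q_{s,\ka}+\tfrac1{2\pi}\log(-i\ka)\big\|_{L^p(\Omega;L^\infty)}\les(s\ell)^\alpha(s/\ka)^{1/2}.
\end{equation}
\end{lemma}

When several choices of $\fm$ are in use, we take the largest of their $K$.

\begin{proof}
At each point, $\varphi_J(D)u_+$ is Gaussian with variance $O(J)$. Next,
\[
q_{s,\ka}-\E q_{s,\ka}=\frac1\ell\sum_{\eta_1>0,\ \eta_2\ge0}\varphi_s(\eta_2-\eta_1)\frac{\fm(\eta_1/N)\fm(\eta_2/N)}{\eta_2-i\ka}
\big(\bar g_{\eta_1}g_{\eta_2}-\mathbf 1_{\eta_1=\eta_2}\big)e_{\eta_2-\eta_1}.
\]
The Wick monomials in parentheses are orthonormal, so the variance at each point is $O(s/\ka)$.

A polynomial $X$ of degree $k$ in Gaussians satisfies $\|X\|_{L^p}\le(p-1)^{k/2}\|X\|_{L^2}$ for $p\geq2$ \cite[Theorem I.22]{Simon}. By Bernstein's inequality, $\|f\|_{L^\infty}\les(J\ell)^{1/p}\|f\|_{L^p(dx/\ell)}$ if $f$ has frequencies $O(J)$. Hence the $L^p(\Omega;L^\infty)$ norms of the two functions above are
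\[
O\big((J\ell)^{1/p}J^{1/2}\big)\qquad\text{and}\qquad O\big((s\ell)^{1/p}(s/\ka)^{1/2}\big).
\]
Since $|\fm(\eta/N)-1|\les(|\eta|/N)^{\eps/2}$, the differences with the limits $N=\infty$ obey the same bounds multiplied by $(J/N)^{\eps/2}$ and $(\ka/N)^{\eps/2}$, respectively.

For the mean, we compare a Riemann sum with its integral, bounding the error by the total variation:
\[
\E q_{s,\ka}=\frac1\ell\sum_{\eta>0}\frac{\fm(\eta/N)^2}{\eta-i\ka}-c_N
=\frac1{2\pi}\int_0^\infty\fm(\eta/N)^2\Big(\frac1{\eta-i\ka}-\frac{\mathbf 1_{\eta>1}}\eta\Big)d\eta+O(\ka^{-1}).
\]
This is $O(\log2\ka)$. It converges at the rate $(\ka/N)^{\eps/2}\log 2\ka$ to a limit of the form $-\frac1{2\pi}\log(-i\ka)+O(\ka^{-1})$, independent of $\fm$. To conclude, take $p$ large and sum over the dyadic scales and over $N$.
\end{proof}

\subsection{Resolvent estimates}
Let $(u,c)=(\xi_N,c_N)$, $\ld=i\ka$, and $m=(D-\ld)^{-1}$. Define
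\[
\cT_\ka v=\Pi\big(u_-\,m(u_+v)\big)-cv .
\]
For $v\in L^2_+$, the functions $P_J(u_+v)$ and $\Pi(u_-P_Jv)$ involve only frequencies of $u$ of size at most $J$. Therefore
\begin{equation}\label{basic}
\|P_JT_{u_+}\|+\|T_{u_-}P_J\|\les KJ^{\frac12+\eps}.
\end{equation}

\begin{lemma}\label{L:T}
For $s\le\ka\le H$,
\[
\|P_s(\cT_\ka-T_{q_{s,\ka}})P_s\|\les K^2s\ka^{-1+2\eps},\qquad\|P_H\cT_\ka P_H\|\les K^2H^{2\eps}.
\]
\end{lemma}

\begin{proof}
Write $m=\sum_{J\ge\ka}m_J(D)$, where $m_\ka(\eta)=\varphi_\ka(\eta)/(\eta-\ld)$ and $m_J(\eta)=(\varphi_J-\varphi_{J/2})(\eta)/(\eta-\ld)$ for $J>\ka$. The kernel of $m_J(D)$ satisfies $\int_\R|y\check m_J(y)|dy\les J^{-2}$. For $v=P_sv\in L^2_+$,
\[
m_J(D)(u_+v)-(m_J(D)u_+)v=\int_\R\check m_J(y)\,(\varphi_{2J}(D)u_+)(x-y)\,\big(v(x-y)-v(x)\big)dy .
\]
This function has frequencies in $[0,3J]$ and norm $\les KJ^{\frac12+\eps}J^{-2}s\|v\|$. Applying $T_{u_-}$, using \eqref{basic}, and summing over $J$ gives the first bound.

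On $\{\eta\le\ka\}$ (for $J=\ka$) and on $\{\eta\sim J\}$ (for $J>\ka$), the symbol $(\eta-i\ka)^{-1}-(\eta-iH)^{-1}$ is $O(\min(J^{-1},HJ^{-2}))$. So \eqref{basic} gives $\|\cT_\ka-\cT_H\|\les K^2H^{2\eps}$. The second bound now follows from the first with $s=\ka=H$.
\end{proof}

Let $\Delta_\ka=P_\ka$ and $\Delta_J=P_J-P_{J/2}$ for $J>\ka$, and put
\[
\|v\|_{(r)}=\sup_{J\ge\ka}(J/\ka)^r\|\Delta_Jv\|,\qquad b=K\ka^{-\frac12+\eps}.
\]
Summing \eqref{basic} and Lemma \ref{L:T} over dyadic blocks, we get
\begin{equation}\label{three}
\begin{gathered}
\|m(u_+v)\|_{(1/4)}\les b\|v\|,\qquad\|T_{u_-}v\|\les\ka b\|v\|_{(3/4)},\\
\|\Delta_J\cT_\ka v\|\les K^2J^{2\eps}\|v\|_{(1/4)},\qquad\|m\cT_\ka v\|_{(3/4)}\les b^2\|v\|_{(1/4)}.
\end{gathered}
\end{equation}
Also $\|mf\|_{(3/4)}\les\ka^{-1}\|f\|$. If $v=R_N(\ld)a$, then $v$ and $v^\sharp=v-m(u_+v)$ solve
\begin{equation}\label{system}
v=m(u_+v)+v^\sharp,\qquad v^\sharp=ma+m\cT_\ka v+mT_{u_-}v^\sharp .
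\end{equation}
Hence there is an absolute constant $b_0>0$ such that, when $b\le b_0$,
\begin{equation}\label{apriori}
\|v\|_{(1/4)}+\|v^\sharp\|_{(3/4)}\les\ka^{-1}\|a\|,\qquad\|v-ma\|_{(1/4)}\les b\ka^{-1}\|a\|.
\end{equation}
The condition $b\le b_0$ holds for some $\ka\les K^3$. For every $\ka$, we deduce
\begin{equation}\label{approxid}
\|\ld R_N(\ld)a+a\|\les\|Dma\|+K\ka^{-\frac12+\eps}\|a\|,
\end{equation}
since this is trivial when $b>b_0$.

\begin{proof}[Proof of Proposition \ref{P1}]
Choose $\ld_0=i\ka$ with $b\le b_0$ and $\ka\les K^3$. Each expression estimated above is linear or bilinear in $\Xi$. Subtracting the systems \eqref{system} for $N$ and $N'$ therefore gives
\[
\|R_N(\ld_0)-R_{N'}(\ld_0)\|\les\|\Xi_N-\Xi_{N'}\|,
\]
also when two different cutoffs are used. For nonreal $\ld$,
\[
R_N(\ld)-R_{N'}(\ld)=\big(1+(\ld-\ld_0)R_N(\ld)\big)\big(R_N(\ld_0)-R_{N'}(\ld_0)\big)\big(1+(\ld-\ld_0)R_{N'}(\ld)\big).
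\]
This proves convergence at the stated rate. The limits satisfy the resolvent identity, $R(\ld)^*=R(\bar\ld)$, and \eqref{approxid}. Thus $-i\ka R(i\ka)\to1$ strongly, and $R$ is the resolvent of a self-adjoint operator.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
If $b>b_0$, then $\ka\les K^3$, and the operator has norm $\les\ka+Ks\les K^6s/\ka$. Suppose that $b\le b_0$, and let $a=P_sa$ with $\|a\|=1$. By \eqref{basic} and \eqref{three}--\eqref{apriori},
\[
\|\ld v+a\|_{(1/4)}\les Ks\ka^{-\frac12+\eps},\qquad
\|v^\sharp-ma\|_{(3/4)}\les\ka^{-1}\big(b^2+\|T_{u_-}ma\|\big)\les K^2s\ka^{-2+2\eps}.
\]
The system \eqref{system} reads $\ld v+a=Dv-u_+v-\cT_\ka v-T_{u_-}v^\sharp$. Multiply by $\ld$, apply $P_s$, and replace $\ld v$ and $\ld v^\sharp$ on the right by $-a$. The two bounds above, with \eqref{basic} and \eqref{three}, yield
\[
\big\|P_s\big(\ld^2R_N(\ld)+\ld+D-T_u-\cT_\ka\big)P_s\big\|\les K^3s^2\ka^{-\frac12+3\eps}.
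\]
We conclude by Lemma \ref{L:T}, \eqref{qsmall}, and Fatou's lemma as $N\to\infty$.
\end{proof}

\section{On the periodic dynamics}\label{S3}

\subsection{The Lax pair and the explicit formula}
Given a self-adjoint operator $L$ on $L^2_+$ and a real function $\psi$, define $V[\psi]$ by
\[
V[\psi]e_{kh}=\big(Se^{-i\psi(L)}\big)^k1,\qquad k\ge0 .
\]
The operator $Se^{-i\psi(L)}$ is an isometry whose range is orthogonal to $1$. So these vectors are orthonormal and $V[\psi]$ is an isometry. We write $V_t=V[\psi_t]$, where $\psi_t(\nu)=th(2\nu+h)$.

We use the following known facts for smooth real $u$. They are proved for the period $2\pi$, and the general case follows by scaling.

\smallskip\noindent
(a) \cite[Section 2]{GK} The operator $L_u$ has compact resolvent, and its eigenvalues are simple and at least $h$ apart. Moreover, $L_uS=S(L_u+h)-\ip{S\,\cdot}{u}1$.

\smallskip\noindent
(b) \cite[Section 2]{GK}, \cite{G} If $u$ solves \eqref{BO}, then $\dt L_u=[B_u,L_u]$, with the skew-adjoint operator $B_u=iD^2+2T_{\dx u_+}-2iDT_u$. Furthermore, $L_{u(t)}=V_t^*L_{u(0)}V_t$, where $V_t$ is built from $L_{u(0)}$ and is unitary.

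\smallskip
The last statement is the operator form of G\'erard's explicit formula. It follows by integrating the identities $B_u1=0$ and $[B_u,S]=ihS(2L_u+h)$.

By (a), the operator $R_N(\ld)S-SR_N(\ld-h)$ has range in $\mathbb C\,R_N(\ld)1$. Pairing with $1$ and letting $N\to\infty$, we obtain
\begin{equation}\label{shift}
R(\ld)Sf=SR(\ld-h)f+\frac{\ip{R(\ld)Sf}1}{\ip{R(\ld)1}1}R(\ld)1 .
\end{equation}
The denominator has nonzero imaginary part.

Let $R^N_t(\ld)$ be the resolvent of $L_{v_N(t)}+c_N$. With $V_t$ built from $\cL$, put
\[
R_t(\ld)=V_t^*R(\ld)V_t .
\]
By (b) and Proposition \ref{P1}, almost surely $R^N_t(\ld)\to R_t(\ld)$ in the weak operator topology, locally uniformly in $t$.

Finally, write $B_u=-iD^2+2T_{\dx u_+}+2iDL_u$, and use this in $B_uR$ and in $RB_u=-RB_u^*$. Since $P_sT_{\dx u_+}=P_sT_{\dx u_+}P_s$, the matrix $Y=P_sR^N_t(\ld)P_s$ solves
\begin{equation}\label{lax}
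\dt Y=-i[D^2-2\ld D,Y]+2ZY+2YZ^*,\qquad Z=P_sT_{\dx u_+}P_s,
\end{equation}
with $u=v_N$.

\subsection{Invariance of the law of the resolvent}
In this subsection we use the sharp cutoff, and constants may depend on $\ell$. Put $P_N^\perp=1-P_N$ and $\|v\|_*=\|v\|+\|\cL_Nv\|$.

\begin{lemma}\label{L:tail}
There are random variables $X_N$ with $\|X_N\|_{L^p(\Omega)}\les N^{-1/25}$ such that
\[
\|P_N^\perp(v\bar v')\|_{H^{1/2}}\le X_N\|v\|_*\|v'\|_*\qquad\text{for all }v,v'\in H^1\cap L^2_+ .
\]
\end{lemma}

\begin{proof}
The frequencies above $N$ of $v\bar v'$ are those of $T_{\bar v'}P_N^\perp v$. The operator $T_{\bar v'}$ commutes with $S^*$, and $\|f\|^2_{\dot H^{1/2}}=h\sum_{k\ge1}\|S^{*k}f\|^2$ on $L^2_+$. Hence $T_{\bar v'}$ has norm at most $\|v'\|_{L^\infty}$ on $\dot H^{1/2}$. Negative frequencies are treated by conjugation. It is thus enough to bound $\|v\|_{L^\infty}$ and $\|P_N^\perp v\|_{H^{1/2}}$ when $\|v\|_*=1$.

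Use \eqref{apriori} with $\ka\les K^3$. It gives $\|P_n^\perp v\|\les K^Cn^{-1/4}$ and $\|P_n^\perp v^\sharp\|\les K^Cn^{-3/4}$ for $n\ge1$. By Bernstein's inequality,
\[
\|\Delta_Jm(u_+v)\|_{L^\infty}\les KJ^{-1/2}\min(J,N)^{\frac12+\eps}.
\]
Hence $\|v\|_{L^\infty}\les K^CN^\eps$. Next split $v$ at the frequency $n=N^{1/4}$. Since $u$ has frequencies at most $N$,
\[
\|P_N^\perp m(u_+v)\|_{H^{1/2}}\les N^{-\frac12}\Big(KN^{\frac12+\eps}\|P_n^\perp v\|+\sum_{N-n<\eta\le N}|\hat u(\eta)|\Big).
\]
The right-hand side is bounded, uniformly in $v$, by a variable of size $N^{\eps-1/16}$ in $L^p(\Omega)$. The term $v^\sharp$ is smaller. Since $2\eps-\frac1{16}<-\frac1{25}$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:inv}
For each $t$, the matrix entries of the operators $R_t(\ld)$, $\ld\notin\R$, have the same joint law as those of the $R(\ld)$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(\R)$ be real. For smooth real $u$, let $L=L_u+c_N$, with eigenvalues $\nu_n$ and orthonormal eigenfunctions $f_n$. Define
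\[
\Gamma=\sum_n\psi(\nu_n)|f_n|^2,\qquad B=i\sum_n\psi(\nu_n)T_{f_n}T_{\bar f_n}-i\psi(L).
\]
By (a), the number of nonzero terms is bounded independently of $u$ and $N$.

\smallskip\noindent
\textbf{Step 1: a commuting flow.} The operator $B$ is bounded and skew-adjoint. We claim that
\begin{equation}\label{B}
B1=0,\qquad[B,S]=iS\psi(L),\qquad[B,L]=-T_{\dx\Gamma}.
\end{equation}
Let $f=f_n$. The first two identities follow from $T_fT_{\bar f}1=\ip1ff$ and $[T_fT_{\bar f},S]=\ip{S\,\cdot}ff$. For the third, let $\nu=\nu_n-c_N$ and $r=(1-\Pi)(uf)$, so that $Df=(u+\nu)f-r$. Then $T_{\bar f}L_u=(D+\nu)T_{\bar f}-T_{\bar r}$, and so
\[
T_fT_{\bar f}L_u=T_f(D+\nu)T_{\bar f}-T_{f\bar r}.
\]
Subtracting the adjoint gives $[T_fT_{\bar f},L_u]=-T_{f\bar r-\bar fr}=-T_{D|f|^2}$. This proves \eqref{B}.

Let $O(\tau,u)$ be a $C_b^\infty$ function of finitely many entries of operators $V[\tau\psi]^*(L-\ld)^{-1}V[\tau\psi]$, where $0\le\tau\le1$. Each entry has the form $\ip{\mathcal W1}1$, where $\mathcal W$ is a word in $S$, $S^*$, resolvents of $L$, and $e^{\pm i\tau\psi(L)}$. By the Helffer--Sj\"ostrand formula \cite[Chapter 2]{Dav}, $e^{\pm i\tau\psi(L)}-1$ is an integral of $(L-z)^{-1}$ against a compactly supported density which vanishes to high order on $\R$.

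Vary $u$ in the direction $\dx\Gamma$. By \eqref{B}, each function of $L$ in $\mathcal W$ varies by its commutator with $B$. Since $\ip{[B,\mathcal W]1}1=0$, the effect is the same as that of fixing $L$ and varying $S$ by $-[B,S]=-iS\psi(L)$. In other words,
\[
\partial_\tau O=d_uO[\dx\Gamma].
\]

\noindent
\textbf{Step 2: truncation.} The function $\Gamma$ is the gradient of the translation invariant functional $\sum_n\int_{\nu_n}^\infty\psi$. Hence the equation $\dot u=P_N\dx\Gamma(u)$ on the real functions in $P_NL^2$ is divergence free and conserves $\|u\|$. By Liouville's theorem, it preserves the law of $\xi_N$.

We have $d_u(L-z)^{-1}[w]=(L-z)^{-1}T_w(L-z)^{-1}$. So $\nabla O$ is an integral of functions $v\bar v'$, and the integral of $\|v\|_*\|v'\|_*$ is bounded by a deterministic constant. In particular $d_uO[P_N\dx\Gamma]$ is bounded for fixed $N$, and invariance shows that its expectation at $u=\xi_N$ is zero. By Lemma \ref{L:tail},
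\[
\Big|\frac d{d\tau}\E\,O(\tau,\xi_N)\Big|\le\E\Big[\|P_N^\perp\nabla O\|_{H^{1/2}}\|P_N^\perp\Gamma\|_{H^{1/2}}\Big]\les N^{-2/25}.
\]
Letting $N\to\infty$, we see that $V[\psi]^*RV[\psi]$ and $R$ have the same law. Now let $\psi\to\psi_t$ pointwise. Then $V[\psi]\to V_t$ strongly, which completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
\noindent\textbf{Step 1: the flow.} For $\eta\ge0$, define
\[
\hat u_\ell(t,\eta)=\lim_{\ka\to\infty}\big\langle\big(\ld^2R_t(\ld)+\ld+\tfrac1{2\pi}\log(-\ld)\big)1,e_\eta\big\rangle,\qquad\ld=i\ka,
\]
and extend by $\hat u_\ell(t,-\eta)=\overline{\hat u_\ell(t,\eta)}$. By Proposition \ref{P2} and Lemma \ref{L:inv}, for each $t$ the limit exists almost surely, $u_\ell(0)=\xi^\ell$, and
\begin{equation}\label{joint}
(u_\ell(t),R_t)\ \text{has the same law as}\ (\xi^\ell,R).
\end{equation}
Thus $R_t$ is almost surely the resolvent of the renormalized Lax operator of $u_\ell(t)$.

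If resolvents of self-adjoint operators converge weakly to such a resolvent, they converge strongly. So we may let $N\to\infty$ in (b), applied to $v_N-c_N$ on the interval from $t$ to $t+t'$. This gives the group property.

\smallskip\noindent\textbf{Step 2: convergence of $v_N$.} In this step constants may depend on $\ell$. Since $V_t1=1$, the number $\ip{R^N_t(\ld)1}1$ does not depend on $t$. Put $W_N=R^N_t(\ld)1/\ip{R_N(\ld)1}1$, and define $W$ in the same way from $R_t$. Apply \eqref{lax} to the vector $1$. As formal power series in $e_h$,
\begin{equation}\label{logW}
2\dx(v_N)_+=\dt\log W_N+\frac{i(D^2-2\ld D)W_N}{W_N}.
\end{equation}
Each coefficient of $\log W_N$ and of the quotient is a polynomial in finitely many coefficients of $W_N$, and these converge locally uniformly in $t$. Hence $\int_0^t\hat v_N(t',\eta)dt'$ converges locally uniformly for every $\eta>0$.

To identify the limit, integrate \eqref{logW} in time, let $N\to\infty$, and then let $\ld=i\ka\to\infty$. By \eqref{approxid} and $V_t1=1$, for $\ka\geq CK^3$ we have
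\begin{equation}\label{Wsmall}
\|W_N(t)-1\|\les K\ka^{-\frac12+\eps}\qquad\text{uniformly in $t$ and $N$}.
\end{equation}
So the logarithm disappears in the limit. By Proposition \ref{P2}, \eqref{joint}, and Fubini's theorem, almost surely $\ld\widehat W(\cdot,\eta)\to-\hat u_\ell(\cdot,\eta)$ in $L^p_\loc(\R)$ for all $\eta>0$ and $p<\infty$. So the quotient tends to $2\dx(u_\ell)_+$ coefficientwise in $L^1_\loc$. The zero modes are constant in time and equal. We conclude that, for all $\eta$,
\begin{equation}\label{primitive}
\int_0^t\hat v_N(t',\eta)dt'\longrightarrow\int_0^t\hat u_\ell(t',\eta)dt'\qquad\text{locally uniformly in }t .
\end{equation}

Given $\eta\ge1$, take $\ka\sim C(K\eta)^3$ with $C$ large. By \eqref{Wsmall}, the holomorphic extension of $W_N$ satisfies $|W_N-1|\le\frac12$ on $\{\Im z\ge1/(2\eta)\}$. Using \eqref{logW} and Cauchy's estimates on $\{\Im z=1/\eta\}$, we bound the left-hand side of \eqref{primitive} by $C(1+|t|)(K\eta)^C$. Therefore $v_N\to u_\ell$ in $\mathcal D'$. Independence of $\fm$ and covariance under translations are clear from the construction.

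\smallskip\noindent\textbf{Step 3: regularity in time.} The matrices $Z(t)$ in \eqref{lax} commute with each other. With $\mathcal J=\exp(-2\int_0^tZ)$, that equation is equivalent to
\[
\dt(\mathcal JY\mathcal J^*)=-i\mathcal J[D^2-2\ld D,Y]\mathcal J^* .
\]
By \eqref{primitive}, this identity passes to the limit. Hence \eqref{lax} holds for $Y=P_sR_t(\ld)P_s$ and $u=u_\ell$.

By \eqref{joint} and Lemma \ref{L:wick}, for $\ld=i\ka$ the operator norm of the right-hand side of \eqref{lax} is $O(\ell^\alpha s^2)$ in $L^p(\Omega)$, at every time. Let $F=u_\ell(t)-u_\ell(t')$. Proposition \ref{P2} gives, for $\ka\geq s$,
\[
\big\|\,\|P_sT_FP_s\|\,\big\|_{L^p(\Omega)}\les\ell^\alpha s^2\big(\ka^{-1/3}+\ka^2|t-t'|\big).
\]
Choosing $\ka\sim|t-t'|^{-3/7}$ bounds this by $\ell^\alpha s^2|t-t'|^{1/7}$. If that choice violates $\ka\ge s$, the same bound follows directly from \eqref{basic}.

Testing on the translates of $\sum_{0\le\eta\le s}e_\eta$ gives $\|\mathcal F_sF\|_{L^\infty}\le\|P_sT_FP_s\|$. Here $\mathcal F_s$ is a Fej\'er multiplier, whose symbol differs from $1$ by at most $\min(1,|\eta|/s)$. Let $\beta=-\frac12(\sigma+\frac12)>0$. Since $u_\ell(t)$ and $u_\ell(t')$ are white noises,
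\[
\|\zeta(1-\mathcal F_s)F\|_{L^p(\Omega;H^\sigma)}\les s^{-\beta}.
\]
Optimizing in $s$ proves \eqref{holder}. Kolmogorov's criterion provides a continuous version of $u_\ell$. \qed

\section{Dependence on the period}\label{S4}

In this section we prove Proposition \ref{P4}. We may assume that $\ell$ is large. We regard both noises as distributions on $\T_\ell$, and mark the objects built from $\xi_2$ with a prime. Write $u=\Phi^\ell_t(\xi_1)$ and $u'=\Phi^{\ell/2}_t(\xi_2)$.

For a smooth potential of period $\ell/2$, the Lax operator on $L^2_+(\T_\ell)=L^2_+(\T_{\ell/2})\oplus SL^2_+(\T_{\ell/2})$ is the direct sum of the Lax operator on $\T_{\ell/2}$ and of its translate by $h$. Passing to the limit, and writing $\widetilde R_t$ for the resolvent on $\T_{\ell/2}$, we get
\begin{equation}\label{bloch}
R_t'(\ld)=\widetilde R_t(\ld)\oplus\widetilde R_t(\ld-h).
\end{equation}
Hence $(u',R'_t)$ has the same law as $(\xi_2,R')$, and Proposition \ref{P2} applies to this pair on $\T_\ell$.

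Until the last step, we assume only that $\xi_1=\xi_2$ on $I=(-\ell/8,\ell/8)$. Set $\gamma=\frac1{400}$ and $M=\ell^\gamma$, and choose dyadic numbers
\[
\Lambda\sim\ell^{1/4},\qquad\ka\sim\ell^\gamma,\qquad s\sim\ell^{\gamma/15}.
\]
The event $\Omega_0=\{K,K'\le\ell^\gamma\}$ has probability $1-O(\ell^{-A})$ for every $A$.

Let $\chi$ be the periodization of $\mathbf 1_{[-\ell/16,\ell/16]}*\big(Mh\,\phi(Mh\,\cdot)\big)$, where $\phi\ge0$ is a Schwartz function of integral one with spectrum in $[-1,1]$. Then $0\le\chi\le1$, the frequencies of $\chi$ lie in $[-Mh,Mh]$, and $\|\dx\chi\|_{L^\infty}\les Mh$. For every $A$, we have $\chi=O(\ell^{-A})$ for $\ell/10\le|x|\le\ell/2$, and $1-\chi=O(\ell^{-A})$, with its derivatives, for $|x|\le\ell/20$.

\subsection{A low-rank commutator}

\begin{lemma}\label{L:rank}
Let $|\Im\ld|\ge1$, $|\ld|\le\ell$, and $R_1,R_2\in\{R(\ld),R'(\ld)\}$. On $\Omega_0$,
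\[
R_1T_\chi-T_\chi R_2=\cE_1+\cE_2,\qquad\|\cE_1\|\les Mh,\quad\|\cE_2\|\les1,\quad\operatorname{rank}\cE_2\le2M .
\]
\end{lemma}

\begin{proof}
Use a mollifier, with $N=\ell^{C_0}$ and $C_0$ a large integer. By Proposition \ref{P1}, the regularized resolvents are within $h$ of their limits. Let $w_1,w_2$ be the mollified potentials corresponding to $R_1,R_2$. They agree on $[-\ell/10,\ell/10]$ and are bounded by a power of $\ell$. So $\|\chi(w_2-w_1)\|_{L^\infty}\les h$. On $L^2_+$,
\[
T_\chi L_{w_2}-L_{w_1}T_\chi=-T_{D\chi}-T_{\chi(w_2-w_1)}+\Pi\chi(1-\Pi)w_2-\Pi w_1(1-\Pi)\chi .
\]
The first two terms have norm $O(Mh)$, and each of the last two has rank at most $M$. Multiply on both sides by the regularized resolvents. The bound on $\|\cE_2\|$ holds because $R_1T_\chi-T_\chi R_2$ has norm at most $2$.
\end{proof}

\subsection{Stability of the explicit formula}
Fix $|t|\le t_0$. Let $U=e^{-i\psi_t(\cL)}$ and $\Psi_k=V_te_{kh}=(SU)^k1$, and define $U'$ and $\Psi_k'$ in the same way.

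\begin{lemma}\label{L:stab}
On $\Omega_0$, for $0\le kh\le s$,
\[
\|\chi(\Psi_k-\Psi_k')\|\les\ell^{-1/40},\qquad\|\Psi_{k+1}-S\Psi_k\|+\|\Psi'_{k+1}-S\Psi'_k\|\les\ell^{-1/20}.
\]
\end{lemma}

\begin{proof}
We shall use the following consequence of Bessel's inequality. If $(a_j)_{j<k}$ and $(a'_j)_{j<k}$ are orthonormal families, then
\begin{equation}\label{bessel}
\sum_{j<k}|\ip{(\cE_1+\cE_2)a_j}{a_j'}|\le k\|\cE_1\|+\|\cE_2\|_{\mathfrak S_1},
\end{equation}
where $\|\cdot\|_{\mathfrak S_1}$ is the trace norm.

Let $\ld=i\Lambda$, $r=-\ld R(\ld)$, and $r'=-\ld R'(\ld)$. These are normal contractions. By \eqref{approxid},
\[
\|r1-1\|=\|r^*1-1\|\les K\Lambda^{-\frac12+\eps}\les\ell^{-1/10},
\]
and likewise for $r'$. In particular $\|S^*r^*1\|\les\ell^{-1/10}$. So \eqref{shift} shows that
\begin{equation}\label{rS}
rS-Sr=\cE_1+\cE_2,\qquad\|\cE_1\|\le h/\Lambda,\qquad\|\cE_2\|_{\mathfrak S_1}\les\ell^{-1/10}.
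\end{equation}
The same is true for $r'$ and $r'^*$.

First, since $r$ commutes with $U$,
\[
\ip{r\Psi_{j+1}}{\Psi_{j+1}}-\ip{r\Psi_j}{\Psi_j}=\ip{S^*(rS-Sr)U\Psi_j}{U\Psi_j}.
\]
Sum over $j<k$ and use \eqref{bessel} and \eqref{rS}. As $kh/\Lambda\les\ell^{-1/10}$, we obtain $\ip{r\Psi_k}{\Psi_k}=1+O(\ell^{-1/10})$. Because $r$ is a contraction, this and the same argument for $r'^*$ give
\begin{equation}\label{tight}
\|r\Psi_k-\Psi_k\|+\|r'^*\Psi'_k-\Psi'_k\|\les\ell^{-1/20}.
\end{equation}
Since $\|(U-1)r\|+\|(U'-1)r'^*\|\les h\Lambda$, the second claim of the lemma follows.

Next let $Q=r'T_\chi r$ and $I_j=\ip{Q\Psi_j}{\Psi_j'}$. Then
\[
I_{j+1}-I_j=\ip{(S^*QS-Q)U\Psi_j}{U'\Psi_j'}+\ip{(U'^*QU-Q)\Psi_j}{\Psi'_j}.
\]
We have $S^*T_\chi S=T_\chi$. By \eqref{rS}, $S^*QS-Q$ is therefore the sum of an operator of norm $O(h/\Lambda)$ and one of trace norm $O(\ell^{-1/10})$. By \eqref{bessel}, the first terms add up to $O(\ell^{-1/10})$.

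For the second terms, note that $Q\cL-\cL'Q=\ld^2(R'(\ld)T_\chi-T_\chi R(\ld))$. Hence
\[
U'^*QU-Q=-2ih\ld^2\int_0^te^{2i\tau h\cL'}\big(R'(\ld)T_\chi-T_\chi R(\ld)\big)e^{-2i\tau h\cL}d\tau .
\]
For each $\tau$, the families $(e^{-2i\tau h\cL}\Psi_j)_j$ and $(e^{-2i\tau h\cL'}\Psi'_j)_j$ are orthonormal. By Lemma \ref{L:rank} and \eqref{bessel}, the second terms add up to
\[
O\big(h\Lambda^2(kMh+M)\big)=O(\ell^{-1/10}).
\]
Finally, $I_0=\hat\chi(0)+O(\ell^{-1/10})$. Together with \eqref{tight}, this yields
\[
\ip{\chi\Psi_k}{\Psi_k'}=\hat\chi(0)+O(\ell^{-1/20}).
\]
The same argument applies to the pairs $(\Psi_k,\Psi_k)$ and $(\Psi_k',\Psi_k')$. Therefore
\[
\|\chi(\Psi_k-\Psi_k')\|^2\le\ip{\chi(\Psi_k-\Psi_k')}{\Psi_k-\Psi_k'}\les\ell^{-1/20}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{P4}}
\noindent\textbf{Step 1: an averaged estimate.} Let $P$ be the projection onto the frequencies in $[1,s-1]$. It has rank $O(s\ell)$, and the range of $\chi P$ lies in $P_sL^2_+$.

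Work on $\Omega_0$. For $kh\in[1,s-1]$ and $|j|\le M$, Lemma \ref{L:stab} gives $\|\Psi_{k+j}-e_{jh}\Psi_k\|\les M\ell^{-1/20}$. Expanding $\chi$ in its Fourier series, we get
\[
\|V_t(\chi e_{kh})-\chi\Psi_k\|\les M^2\ell^{-1/20}\le\ell^{-1/40},
\]
and likewise for $V_t'$. By Lemma \ref{L:stab} again, in the Hilbert--Schmidt norm,
\[
\|V_t\chi P-T_\chi V_tP\|_{\HS}+\|(V_t-V_t')\chi P\|_{\HS}\les(s\ell)^{1/2}\ell^{-1/40}.
\]
Now take $\ld=i\ka$. Up to an error of this size, $P\chi(R_t-R_t')\chi P$ equals
\[
P\chi V_t^*(R-R')T_\chi V_tP .
\]
Lemma \ref{L:rank} applies to both terms in $(R-R')T_\chi=(RT_\chi-T_\chi R)-(R'T_\chi-T_\chi R)$. So the last operator has Hilbert--Schmidt norm $\les(s\ell)^{1/2}Mh+M^{1/2}$. Thus, on $\Omega_0$,
\[
\|P\chi(R_t(\ld)-R_t'(\ld))\chi P\|_{\HS}\les(s\ell)^{1/2}\ell^{-1/40}.
\]
Off $\Omega_0$ we use the trivial bound $O((s\ell)^{1/2})$. Multiply by $\ka^2$ and apply Proposition \ref{P2} to $(u,R_t)$ and $(u',R_t')$. This gives
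\[
\ell^{-1}\E\|P\chi^2(u-u')P\|_{\HS}^2\les s\ka^4\ell^{-1/20}+\ell^{2\alpha}s^5\ka^{-2/3}\les\ell^{-\gamma/4}
\]
for small $\alpha$.

Each Fourier coefficient of $\chi^2(u-u')$ with $|\eta|\le s/4$ occurs at least $\ell$ times in this matrix. For larger $|\eta|$, we use that $u$ and $u'$ are white noises, so these coefficients have second moments $O(\ell^{-1})$. Hence, for some $\delta>0$,
\[
\E\sum_\eta\langle\eta\rangle^{2\sigma}\big|\widehat{\chi^2(u-u')}(\eta)\big|^2\les\ell^{-\gamma/4}+s^{-2\beta}\les\ell^{-2\delta}.
\]
For any periodic distribution $F$, orthogonality in $y$ gives
\[
\ell^{-1}\int_0^\ell\|\zeta(\cdot-y)F\|^2_{H^\sigma(\R)}dy\les\sum_\eta\langle\eta\rangle^{2\sigma}|\hat F(\eta)|^2 .
\]
Moreover, $\chi^{-2}$ and its derivatives are bounded on $[-\ell/20,\ell/20]$. So there is a deterministic $y$, with $|y|\le\ell/32$, such that
\begin{equation}\label{somey}
\E\|\zeta(\cdot-y)(u-u')\|_{H^\sigma}^2\les\ell^{-2\delta}.
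\end{equation}

\noindent\textbf{Step 2: moving $y$ to the origin.} Apply \eqref{somey} to the coupling in which $\xi_1$ and $\xi_2$ are conditionally independent given their common restriction to $I$. After a translation, \eqref{somey} holds with $y=0$ for the conditionally independent coupling on $I_0=I-y\subset(-\ell/5,\ell/5)$.

Let $F=\zeta u$ and $F'=\zeta u'$, and let $F_0$ and $F_0'$ be their conditional expectations given the noise on $I_0$. For this coupling,
\[
\E\|F-F'\|_{H^\sigma}^2=\E\|F-F_0\|_{H^\sigma}^2+\E\|F_0-F_0'\|_{H^\sigma}^2+\E\|F_0'-F'\|_{H^\sigma}^2 .
\]
So each term on the right is $O(\ell^{-2\delta})$. Viewing $F_0$ and $F_0'$ as fixed functions of the noise on $I_0$, these three terms have the same values for every coupling which agrees on $I_0$. The triangle inequality completes the proof. \qed

\section{Proof of Theorem \ref{T1} and Theorem \ref{T2}}\label{S5}

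\subsection{Convergence and invariance}
Fix $\zeta\in C_c^\infty(\R)$ and $t_0\geq1$, and let $d_\ell=\zeta(u_\ell-u_{\ell/2})$. By \eqref{holder} with $p$ large and Kolmogorov's criterion,
\[
\E\|d_\ell\|_{C^{\theta/2}([-t_0,t_0];H^\sigma)}\les\ell^\alpha
\]
for every $\alpha>0$. For $0<\tau\le1$,
\[
\sup_{|t|\le t_0}\|d_\ell(t)\|_{H^\sigma}\le\tau^{\theta/2}\|d_\ell\|_{C^{\theta/2}H^\sigma}+\tau^{-1}\int_{-t_0}^{t_0}\|d_\ell(t)\|_{H^\sigma}dt .
\]
Take $\tau=\ell^{-\delta/2}$ and $\alpha=\delta\theta/8$. By Proposition \ref{P4}, the expectation of the left-hand side is summable over dyadic $\ell$. Hence $u_\ell$ converges almost surely in $C(\R;H^\sigma_\loc)$ to a measurable function $u$ of $\xi$, and $u(0)=\xi$.

On any fixed interval, $u_\ell(t)$ has the law of white noise once $\ell$ is large. So $u(t)$ is white noise on $\R$.

For $y\in\R$ and large $\ell$, the noises $(\xi(\cdot+y))^\ell$ and $\xi^{\ell/2}(\cdot+y)$ agree on $(-\ell/5,\ell/5)$. Proposition \ref{P4} therefore shows that $\Phi_t$ commutes with translations.

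\subsection{The group property}

\begin{lemma}\label{L:subst}
Let $F_\ell$ and $F$ be measurable maps from $H^\sigma_\loc$ to a separable Hilbert space. If $F_\ell(\xi^\ell)\to F(\xi)$ in probability, then $F_\ell(u_\ell(t))\to F(u(t))$ in probability for each $t$.
\end{lemma}

\begin{proof}
Approximate $F$, in probability under white noise, by a continuous map $\mathcal C$. Since $\xi^\ell\to\xi$ in $H^\sigma_\loc$, the difference $F_\ell-\mathcal C$ is small in probability under the law of $\xi^\ell$ for large $\ell$. This is also the law of $u_\ell(t)$. Finally, $\mathcal C(u_\ell(t))\to\mathcal C(u(t))$, and $u(t)$ is white noise.
\end{proof}

Apply the lemma to $F_\ell=\zeta\Phi^\ell_{t'}$ and $F=\zeta\Phi_{t'}$. The identity $u_\ell(t+t')=\Phi_{t'}^\ell(u_\ell(t))$ then passes to the limit. This completes the proof of Theorem \ref{T1}.

\subsection{The equation for the Green function}
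Return to the setting of Section \ref{S4}, with $\Im\ld\ge1$ and $|\ld|\le\ell$. Let $z,z'$ range over a compact subset of the upper half-plane.

For any operator $\cE$, we have $\int_0^\ell\|\cE k_{z'+y}\|^2dy\le\|\cE\|_{\HS}^2$. The explicit form of $k_z$ gives $\|k_z\|\les1$ and $\|(1-\chi)k_{z'+y}\|\les\ell^{-1/2}$ for $|y|\le\ell/32$. Hence, by Lemma \ref{L:rank},
\[
\ell^{-1}\int_{|y|\le\ell/32}\E\|(R(\ld)-R'(\ld))k_{z'+y}\|^2dy\les M/\ell .
\]
By \eqref{bloch},
\[
\ip{R'(\ld)k_{z'}}{k_z}=\tfrac12\big(\cG^{\ell/2}_\ld+e^{ih(z-\bar z')}\cG^{\ell/2}_{\ld-h}\big)(z,z')=\cG^{\ell/2}_\ld(z,z')+O(h).
\]
Step 2 in the proof of Proposition \ref{P4} now gives
\[
\big\|\cG^\ell_\ld[\xi^\ell](z,z')-\cG^{\ell/2}_\ld[\xi^{\ell/2}](z,z')\big\|_{L^2(\Omega)}\les\ell^{-1/4}.
\]
So $\cG_\ld[\xi]$ exists, and it is approached at the rate $\ell^{-1/4}$. Taking $\ld=i\ka$ and $\ell=\ka^8$, and using \eqref{approxid} together with $\|k_z\|^2\to(4\pi\Im z)^{-1}$, we obtain the stated limit as $\ka\to\infty$.

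In Section \ref{S3} we showed that \eqref{lax} holds for $R_t$ and $u_\ell$, for every $s$. Summing its entries against the coefficients of $k_z$ and $k_{z'}$ gives \eqref{green} for $\cG^\ell_\ld[u_\ell(t)]$ and $u_\ell$.

The functions $\cG^\ell_\ld$ are locally uniformly bounded, holomorphic in $z$, and antiholomorphic in $z'$. By Lemma \ref{L:subst} and Cauchy's estimates, $\cG^\ell_\ld[u_\ell(t)]\to\cG_\ld[u(t)]$ in $L^2(\Omega)$ for each $t$, together with all derivatives in $z$ and $\bar z'$. Also $(u_\ell)_+'(t,z)\to u_+'(t,z)$ in $L^2(\Omega)$. Indeed, $u_\ell(t)\to u(t)$ locally, and the region $\{|x|>n\}$ contributes $O(n^{-1})$ to the defining integral, uniformly in $\ell$. By invariance, all these quantities are bounded in $L^2(\Omega)$ uniformly in $t$ and $\ell$. Dominated convergence in time gives \eqref{green} for $u$, and Theorem \ref{T2} follows. \qed

\end{document}
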